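\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\renewcommand{\H}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\inte}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{A Rigidity Theorem for Dual Metrics of Convex Sets in Hyperbolic 3-Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The dual metric of a convex set in hyperbolic 3-space is the path metric on its surface of support planes. We prove the dual form of Pogorelov's rigidity theorem: a compact convex body, with no assumption of smoothness or strict convexity, is determined up to isometry by its dual metric. We also prove this for non-compact convex sets without asymptotic support planes, under a conformality condition at infinity which allows ideal boundaries of any dimension. As a corollary, a compact hyperbolic 3-manifold with arbitrary convex boundary, disjoint from its convex core, is determined by its topology and its dual metric. For compact bodies and manifolds this was known when the boundary is polyhedral, or smooth and positively curved. The proof uses the CAT(0) cone over the dual surface, a contracting retraction, and a count of fixed points.
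\end{abstract}

\maketitle

\section{Introduction}

\noindent{\bf Background and main result.}
A convex surface in the hyperbolic 3-space $\H^3$ carries two natural path metrics. The first is the induced metric. By Pogorelov's theorem~\cite{Pog}, it determines a compact convex body, however irregular the body may be. Luo, Luo and Rao~\cite{LLR} extended this to closed convex sets whose ideal boundary has zero length. Further rigidity theorems for the induced metric have since been proved by Zhao~\cite{Zhao} and, for convex cores, by Dular and Schlenker~\cite{DS2}.

The second is the dual metric, which measures how the support planes turn. It stands behind the circle pattern side of discrete conformal geometry, as the induced metric stands behind vertex scaling. View $\H^3$ as the hyperboloid in the Minkowski space $\R^{1,3}$, and let $X\subsetneq\H^3$ be a closed convex set with non-empty interior. Its \emph{dual surface} is the set of outward unit normals of its support planes,
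\[
X^*=\{n\in\R^{1,3}:\ \lan n,n\ran=1,\ \lan n,x\ran\le 0\text{ for all }x\in X,\text{ with equality for some }x\in X\}.
\]
The \emph{dual metric} $d^*$ is the infimum of $\int\sqrt{\lan\dot n,\dot n\ran}$ over Lipschitz paths in $X^*$, and is infinite between different components. For a smooth, positively curved boundary it is the third fundamental form. For a polyhedron it is a spherical cone metric whose edge lengths are the exterior dihedral angles.

\begin{theorem}[Rivin--Hodgson, \cite{RH}]
Two compact convex polyhedra in $\H^3$ with isometric dual surfaces are congruent.
\end{theorem}

Schlenker~\cite{S96} proved the same for smooth bodies with positive definite second fundamental form. To our knowledge, the statement for general convex bodies has remained open. It is our first result.

\begin{theorem}\label{compact}
Let $X_1$ and $X_2$ be compact convex bodies in $\H^3$. Then every isometry $X_1^*\to X_2^*$ is induced by an isometry of $\H^3$.
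\end{theorem}

For non-compact $X$, let $\Lambda\subset\Sp^2=\partial\H^3$ be its ideal boundary. We call $X$ \emph{thick at infinity} if every plane whose closure meets $\Lambda$ meets the interior of $X$. This excludes asymptotic support planes, along which the dual metric degenerates. A sequence of support planes may shrink to a point of $\Lambda$, and in this way $X^*\cup\Lambda$ is a topological sphere. Our main theorem contains Theorem~\ref{compact} as the case of empty ideal boundary.

\begin{theorem}\label{main}
Let $X_1,X_2\subsetneq\H^3$ be closed convex sets with non-empty interior which are thick at infinity, and let $\Lambda_1,\Lambda_2$ be their ideal boundaries. Let $f:X_1^*\to X_2^*$ be an isometry. Suppose that one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item The sets $\Lambda_i$ are totally disconnected, and $\Lambda_1\times\Lambda_2$ has zero 2-dimensional Hausdorff measure.
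\item The map $f$ extends to a homeomorphism $X_1^*\cup\Lambda_1\to X_2^*\cup\Lambda_2$ which is conformal or anticonformal on the interior of $\Lambda_1$. The frontier $\partial\Lambda_1$ has zero area, and on it the extension agrees with a quasiconformal homeomorphism of $\Sp^2$, of either orientation.
\end{enumerate}
Then $f$ is induced by an isometry of $\H^3$.
\end{theorem}

Condition (a) holds if both $\Lambda_i$ are countable, or if both have upper Minkowski dimension less than one. Case (b) addresses the uniqueness part of the dual Weyl problem for unbounded convex domains, raised by Schlenker in \cite[\S1.3]{S21}.

Some condition at infinity is necessary. Fix $K\in(-1,0)$. By a theorem of Labourie~\cite{Lab}, each end of a quasi-Fuchsian manifold contains a convex surface of constant curvature $K$. The lifts of these two surfaces bound a convex set in $\H^3$ whose dual surface consists of two complete planes of curvature $K/(1+K)$. So all these convex sets have isometric duals, although their ideal boundaries are in general not M\"obius equivalent.

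\bigskip
\noindent{\bf Applications to hyperbolic 3-manifolds.}
Let $M_1,M_2$ be compact connected orientable hyperbolic 3-manifolds with non-empty convex boundary. This means that $M_i=X_i/\Gamma_i$, where $X_i\subsetneq\H^3$ is a closed convex set with non-empty interior. We say that a homeomorphism $\varphi:M_1\to M_2$ \emph{preserves the dual metric} if there is an isometry $X_1^*\to X_2^*$ which is equivariant with respect to $\varphi_*:\Gamma_1\to\Gamma_2$. For smooth, positively curved boundaries, this holds when $\varphi|_{\partial M_1}$ is isotopic to an isometry of the third fundamental forms.

\begin{theorem}\label{manifold}
Suppose that neither $\partial M_1$ nor $\partial M_2$ contains a complete geodesic of the ambient manifold. Then every homeomorphism $M_1\to M_2$ which preserves the dual metric is homotopic to an isometry.
\end{theorem}

This is due to Schlenker~\cite{S06} for smooth, positively curved boundaries (see also Chen--Schlenker~\cite{CS}), and to Prosanov~\cite{Pro} for strictly polyhedral ones. The hypothesis says that the boundary is disjoint from the convex core. On the boundary of the core itself, the dual metric degenerates to the bending lamination, and rigidity is a theorem of Dular and Schlenker~\cite{DS1}.

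Theorem~\ref{main} needs no group action. Quasicircles have zero area, and quasisymmetric maps between them extend quasiconformally to $\Sp^2$. Hence we have the following.

\begin{corollary}
Let $X_1,X_2$ be as in Theorem~\ref{main}, and suppose that $\Lambda_1,\Lambda_2$ are quasicircles. If an isometry $X_1^*\to X_2^*$ extends continuously to a quasisymmetric map $\Lambda_1\to\Lambda_2$, then it is induced by an isometry of $\H^3$.
\end{corollary}

Existence results in this setting, for surfaces of constant curvature, are in \cite{BDMS}.

\bigskip
\noindent{\bf Main ideas of the proof.}
The proof in \cite{LLR} passes to $\R^3$ by the Pogorelov map and then applies Pogorelov's theorem. We use neither. The dual surfaces lie in the Lorentzian de Sitter space, where nearest point projections do not shorten curves, so we first move the problem to a space of nonpositive curvature.

The cone $Y$ over the common dual surface is CAT(0). Once a base point is chosen, the support functions of $X_1$ and $X_2$ become convex functions on $Y$, and their graphs in $Y\times\R$ are flat. Projecting the lower graph onto the upper one produces a local contraction of the sphere of directions at the base point.

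Next we count the fixed points of these contractions. Each has index $+1$. It follows that there are exactly two for almost every relative position of $X_1$ and $X_2$.

Finally, suppose that two opposite support planes are farther apart in $X_2$ than in $X_1$. We position the sets so that these planes are both fixed points, and rotate about their axis until a third fixed point appears. This contradiction shows that widths are preserved, and linear algebra completes the proof.

Counting fixed points of nonnegative index is the method of Schramm~\cite{Sch} and He--Schramm~\cite{HS} for circle packings and circle domains. Translating towards the pole before projecting is an idea of Lytchak and Petrunin~\cite{LP}. Encoding a convex body by a function on its intrinsic surface goes back to Volkov; see \cite{BI}. The curvature bound for dual surfaces is known for polyhedra~\cite{RH,CD}, and convex spacelike surfaces are studied in \cite{FS}. We prove the version that we need.

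\bigskip
\noindent{\bf An open problem.}
This paper concerns uniqueness only, and we do not prove that a given metric is realized. Also, condition (a) is not implied by the zero length condition of \cite{LLR}. This leaves the following dual Painlev\'e problem.

\begin{problem}
Which compact sets $\Lambda\subset\Sp^2$ have the property that every convex set which is thick at infinity, with ideal boundary $\Lambda$, is determined by its dual metric alone? Is zero length sufficient?
\end{problem}

\noindent{\bf Organization.}
Section~\ref{prelim} fixes notation and recalls the coincidence index. In Section~\ref{cone} we study the cone over the dual surface and construct the contraction. Section~\ref{count} contains two counting results. Theorems~\ref{main} and~\ref{manifold} are proved in Section~\ref{proof}.

\section{Preliminaries}\label{prelim}

Let $\lan x,y\ran=-x_0y_0+x_1y_1+x_2y_2+x_3y_3$. We identify $\Sp^2$ with the set of future null rays. A non-zero vector $v$ is \emph{causal} if $\lan v,v\ran\le0$. Given $o\in\H^3$, write each vector $n\notin\R o$ as
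\[
n=h_o(n)\,o+c\,u_o(n),\qquad h_o(n)=-\lan n,o\ran,\quad c=\sqrt{\lan n,n\ran+h_o(n)^2},
\]
where $u_o(n)$ is a unit vector in $T_o\H^3=o^\perp$. We identify a unit vector $u$ at $o$ with the ideal point $o+u$. If $n$ is a unit spacelike vector, then $h_o(n)=\sinh t$, where $t$ is the signed distance from $o$ to the plane $n^\perp$. If $n$ is future null, then $h_o(n)=e^t$, where $t$ is the signed distance from $o$ to the horosphere $\{x:h_x(n)=1\}$. In both cases we write $t=t_o(n)$.

\begin{lemma}\label{causal}
Let $n\ne n'$ be both unit spacelike or both future null. If $u_o(n)=u_o(n')$, then $h_o(n)\ne h_o(n')$ and $n'-n$ is causal.
\end{lemma}

\begin{proof}
The coefficient $c$ is a 1-Lipschitz function of $h_o$.
\end{proof}

Let $X$ be as in Theorem~\ref{main}. Take any $o\in\H^3$ and coordinates with $o=(1,0,0,0)$. Let $\overline X\subset\R^3$ be the closure of $X$ in the Klein model, and let
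\[
\phi(v)=\max\{k\cdot v:k\in\overline X\}.
\]
This function is convex, positively homogeneous and 1-Lipschitz. For $v\neq0$ we have $-|v|<\phi(v)\le|v|$, with equality exactly when $v/|v|\in\Lambda$. If $\phi(v)<|v|$, then thickness says that the maximum is attained only in the open unit ball. Hence $\phi$ has Lipschitz constant less than one near such a point $v$, and
\[
X^*=\{(\phi(v),v):|v|^2-\phi(v)^2=1\}.
\]
Thus $X^*\cup\Lambda$ is the space of rays in the graph of $\phi$, and $u_o:X^*\cup\Lambda\to\Sp^2$ is a homeomorphism. The function $h_o$ on $X^*$ tends to $+\infty$ at $\Lambda$, and it is positive if $o\in\inte X$. The metric $d^*$ is locally bi-Lipschitz to the spherical metric. The \emph{face} $\{x\in X:\lan n,x\ran=0\}$ of $n\in X^*$ is non-empty and compact, and depends upper semicontinuously on $n$.

Let $\alpha,\beta$ be continuous maps from an oriented surface to $\Sp^2$. Let $Z$ be a compact, relatively open subset of the coincidence set $\{\alpha=\beta\}$ which is disjoint from the boundary of the surface. The \emph{index} of $Z$ is the intersection number of $(\alpha,\beta)$ with the diagonal near $Z$. It is additive, and it is invariant under homotopies in which these coincidences stay in a compact subset of the interior. On a sphere the total index is $\deg\alpha+\deg\beta$. Suppose that, near a coincidence, one of the two maps is an orientation preserving homeomorphism, and the other is its composition with a strict contraction. Then the coincidence is isolated and has index $+1$.

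Finally, we use the following fact \cite[II.2.4]{BH}. If $K$ is a non-empty complete convex subset of a CAT(0) space, then the nearest point projection $\pi$ onto $K$ is well defined and 1-Lipschitz, and
\[
d(z,k)^2\ge d(z,\pi z)^2+d(\pi z,k)^2\qquad\text{for all }k\in K.
\]

\section{Basic properties of the dual cone}\label{cone}

\subsection{The cone is CAT(0)}

Let $Y$ be the Euclidean cone over $(X^*,d^*)$, with metric
\[
d(rn,r'n')^2=r^2+r'^2-2rr'\cos\min\{d^*(n,n'),\pi\}.
\]
As a set, $Y=\{rn:r\ge0,\ n\in X^*\}\subset\R^{1,3}$, so each function $h_q$ with $q\in\H^3$ is defined on $Y$.

\begin{proposition}\label{cat}
The following statements hold.
\begin{enumerate}[label=(\roman*)]
\item The space $Y$ is CAT(0), and every function $h_q$ is convex on it.
\item If a Lipschitz curve $c$ in $Y-\{0\}$ is differentiable at $t$, then its metric speed at $t$ is $\sqrt{\lan\dot c,\dot c\ran}$.
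\end{enumerate}
\end{proposition}

\begin{proof}
Use coordinates centered at a point of $\inte X$, so that $\phi(v)\ge\kappa|v|$ for some $\kappa>0$. Give $\R^3$ the pseudo-metric defined by the length $L=\int(|\dot v|^2-\dot\phi^2)^{1/2}$ of Lipschitz curves. Put $r=(|v|^2-\phi^2)^{1/2}$. Where $r>0$, the length element is $dr^2+r^2\lan dn,dn\ran$. The set $\{r=0\}$ consists of rays of length zero. So the associated metric space is $Y$, with $\{r=0\}$ collapsed to the apex.

By Jensen's inequality on a straight segment,
\begin{equation}\label{chord}
d(v,v')^2\le L([v,v'])^2\le |v-v'|^2-(\phi(v)-\phi(v'))^2 .
\end{equation}
For a Lipschitz curve, the sums of the square roots of the right side over fine equal partitions converge to $L$, because difference quotients converge to the derivative in $L^1$. Hence $d$ can be computed with polygonal curves.

\emph{(i)} Let $\phi_\epsilon=(1-\epsilon)\,\phi*\chi_\epsilon$, where $\chi_\epsilon$ is a mollifier supported in the $\epsilon$-ball. Let $L_\epsilon$ and $d_\epsilon$ be the corresponding length and distance. The graph of $\phi_\epsilon$ is a complete smooth convex spacelike hypersurface. By the Gauss equation its sectional curvature is nonpositive, so it is CAT(0). The acceleration of a geodesic on it is a nonnegative multiple of the future unit normal, so each $h_q$ is convex on it.

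We claim that $d_\epsilon\to d$. Since $p\mapsto(|\dot v|^2-p^2)^{1/2}$ is concave and even, every curve $c$ from $v$ to $v'$ satisfies
\[
L_\epsilon(c)\ge\int L(c-a)\chi_\epsilon(a)\,da\ge d(v,v')-2\epsilon .
\]
On the other hand, $L_\epsilon(c)\to L(c)$ for polygonal $c$, since derivatives of convergent convex functions of one variable converge almost everywhere. This proves the claim. The convergence is locally uniform, as all these distances are bounded by the Euclidean one.

By the convexity of $\phi_\epsilon$ along geodesics, the $d_\epsilon$-geodesics from $v$ to $v'$ stay in a fixed Euclidean ball. The image of this ball in $Y$ is compact, so a subsequence of them converges to a geodesic of $Y$. The CAT(0) inequality passes to the limit. So does the convexity inequality for $h_q$, since $h_q\ge0$ on $\{r=0\}$ and $h_q=0$ at the apex.

\emph{(ii)} The upper bound follows from \eqref{chord}. For the lower bound, let $x$ be in the face of $c(t)$. The function $\lan c,x\ran$ has a maximum at $t$, so $\lan\dot c,x\ran=0$. We may assume that $\dot c\neq0$, and we let $w$ be its unit vector. By the same reasoning, the velocity of any curve near $c(t)$ is orthogonal to some $x'\in\H^3$ near that face. On $x'^\perp$ the functional $\lan\cdot,w\ran$ has norm $(1+\lan w,x'\ran^2)^{1/2}$. Hence it is $(1+o(1))$-Lipschitz on small neighborhoods of $c(t)$ in $Y$, and the speed is at least $\lan\dot c,w\ran$.
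\end{proof}

\subsection{The contraction}\label{setup}

From now on we are in the setting of Theorem~\ref{main}. In case (a), the points of $\Lambda_i$ are the ends of $X_i^*$. So in both cases $f$ extends to a homeomorphism on
\[
\overline S=X_1^*\cup\Lambda_1 .
\]
Put $E=\partial\Lambda_1$ and $S=\overline S-E$. Then $S$ is open and dense in $\overline S$.

We define two maps $n_1,n_2:S\to\R^{1,3}$. On $X_1^*$, let $n_1(\sigma)=\sigma$ and $n_2(\sigma)=f(\sigma)$. On $\inte\Lambda_1$, let $n_1$ be any smooth future null lift of the identity. There $f$ preserves angles, so it has a future null lift $n_2$ with $\lan dn_2,dn_2\ran=\lan dn_1,dn_1\ran$. For $\xi\in E$, the symbols $n_1(\xi)$ and $n_2(\xi)$ denote the null rays $\xi$ and $f(\xi)$. Each $u_o\circ n_i:\overline S\to\Sp^2$ is a homeomorphism. After composing $f$ with a reflection, we orient $\overline S$ so that all of them preserve orientation.

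Let $G$ be the group of orientation preserving isometries of $\H^3$. Fix $o_1\in\inte X_1$. For $A\in G$ we abbreviate
\[
h_1=h_{o_1}(n_1),\quad u_1=u_{o_1}(n_1),\quad h_2=h_{o_1}(An_2),\quad u_2=u_{o_1}(An_2).
\]
Let $\theta=h_1/\sqrt{1+h_1^2}$ on $X_1^*$ and $\theta=1$ on $\Lambda_1$. This function is continuous on $\overline S$, and its minimum $\kappa$ is positive.

\begin{proposition}\label{retract}
For $\tau\in[0,1]$, $A\in G$ and $\sigma\in S$ with $h_2\ge h_1$, there are unit vectors $\beta_\tau(A,\sigma)\in T_{o_1}\H^3$, continuous in all variables, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $\tau=0$ or $h_1=h_2$, then $\beta_\tau=u_2$. If $R\in G$ fixes $o_1$, then $\beta_\tau(RA,\sigma)=R\beta_\tau(A,\sigma)$.
\item $\beta_\tau\cdot u_2\ge\theta$.
\item If $h_2>h_1$ and $\beta_\tau=u_1$, then $An_2-n_1$ is future causal.
\item On $\{h_2>h_1\}$, the map $\beta_1\circ u_1^{-1}$ is locally a strict contraction of the unit sphere.
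\end{enumerate}
\end{proposition}

\begin{proof}
On $\inte\Lambda_1$, put $\beta_\tau=u_2$. There $h_1|du_1|=h_2|du_2|$, which gives (iv), and (iii) is Lemma~\ref{causal}.

Now consider $X_1^*$, and let $Y$ be its cone. Since $f$ is an isometry, Proposition~\ref{cat} shows that the homogeneous extensions of both $h_1$ and $h_2$ are convex on $Y$. The space $W=Y\times\R$ is CAT(0). Write $|z|$ for the distance from $z\in W$ to the origin, and $z+\lambda e$ for the translate of $z$ by $\lambda$ in the factor $\R$. For $z,z'\neq0$, the formula for the cone metric gives
\begin{equation}\label{cosine}
d(z,z')^2=(|z|-|z'|)^2+|z||z'|\,d\big(z/|z|,\,z'/|z'|\big)^2 .
\end{equation}
Let $\mathcal G_i\subset W$ be the graph of $h_i$. Define $P_i:\mathcal G_i\to T_{o_1}\H^3$ by
\[
P_i\big(r\sigma,rh_i(\sigma)\big)=r\sqrt{1+h_i(\sigma)^2}\;u_i(\sigma).
\]
Then $|P_iz|=|z|$. By Proposition~\ref{cat}(ii), $P_i$ preserves the lengths of curves away from the origin.

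Let $K\subset W$ be the epigraph of $h_2$, which is a convex cone. Its closed bounded subsets are compact, being images of compact subsets of $\R^3\times\R$ in the model of Proposition~\ref{cat}. So the projection $\pi:W\to K$ is 1-Lipschitz and commutes with dilations. By convexity of $h_2$, it maps $W-K$ into $\mathcal G_2$. It does not decrease the last coordinate, because $K+\lambda e\subset K$ for $\lambda\geq 0$. It also depends continuously on $A$. Indeed, if $A_j\to A$, then bounded sequences in the epigraphs $K_j$ subconverge to points of $K$, and each point of $K$ is a limit of points of $K_j$ on the same vertical line.

Given $\sigma$ with $h_2\geq h_1$, put
\[
a=\frac{(\sigma,h_1)}{\sqrt{1+h_1^2}}\in\mathcal G_1,\qquad
\lambda_0=\frac{h_2-h_1}{\sqrt{1+h_1^2}},\qquad
y_\lambda=\pi(a+\lambda e)\in\mathcal G_2\quad(0\le\lambda\le\lambda_0).
\]
Then $|a|=1$, the last coordinate of $a$ is $\theta$, and $y_{\lambda_0}=a+\lambda_0e$. The curve $\lambda\mapsto y_\lambda$ is 1-Lipschitz. Therefore
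\begin{equation}\label{est}
\lambda+\theta\le|y_\lambda|\le1+\lambda,\qquad |P_2y_{\lambda_0}-P_2y_\lambda|\le\lambda_0-\lambda .
\end{equation}

Suppose that $\lambda_0>0$. Then $|y_0|<1$ and $|y_{\lambda_0}|\ge1+\theta\lambda_0$. So there is $\lambda_*\in(0,\lambda_0)$ with
\[
|y_{\lambda_*}|=1+\frac{\kappa\lambda_*}{1+\lambda_*}.
\]
In terms of $\rho=1/\lambda_*$, this equation reads
\begin{equation}\label{rho}
|\pi(\rho a+e)|-\rho=\frac{\kappa\rho}{1+\rho}.
\end{equation}
The left side is non-increasing in $\rho$, and the right side is strictly increasing. Hence $\lambda_*$ is unique and continuous, and $|y_\lambda|\ge1$ for $\lambda_*\le\lambda\le\lambda_0$. If $\lambda_0=0$, put $\lambda_*=0$. Define
\[
\beta_\tau=\frac{P_2y_\lambda}{|y_\lambda|},\qquad \lambda=(1-\tau)\lambda_0+\tau\lambda_* .
\]

\emph{(i)} This is immediate, since $K$ depends on $A$ only through $A^{-1}o_1$.

\emph{(ii)} We have $P_2y_{\lambda_0}=|y_{\lambda_0}|u_2$. By \eqref{est},
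\[
P_2y_\lambda\cdot u_2\ge(\lambda_0+\theta)-(\lambda_0-\lambda)\ge\theta(1+\lambda)\ge\theta|y_\lambda| .
\]

\emph{(iii)} The vector $An_2-n_1$ is a positive multiple of $\lambda_0o_1+(P_2y_{\lambda_0}-u_1)$. If $P_2y_\lambda=|y_\lambda|u_1$, then \eqref{est} gives
\[
|P_2y_{\lambda_0}-u_1|\le(\lambda_0-\lambda)+(|y_\lambda|-1)\le\lambda_0 .
\]

\emph{(iv)} Take $\sigma,\sigma'$ with $h_2>h_1$, and put $z=\pi(\rho a+e)$ and $z'=\pi(\rho'a'+e)$. Then $d(z,z')\le d(\rho a,\rho'a')$. By \eqref{rho}, $\big||z|-|z'|\big|\ge|\rho-\rho'|$. So \eqref{cosine} gives
\[
d\big(z/|z|,z'/|z'|\big)^2\le\frac{\rho\rho'}{|z||z'|}\,d(a,a')^2 .
\]
The factor $\rho/|z|=1/|y_{\lambda_*}|$ is continuous and less than one. Finally, $P_1a=u_1$ and $P_2(z/|z|)=\beta_1$, and the maps $P_i$ preserve lengths.
\end{proof}

\section{Two counting results}\label{count}

Fix also a point $o_2\in\inte X_2$. Exchange the roles of $(X_1,o_1)$ and $(AX_2,Ao_2)$ in Proposition~\ref{retract}. This gives unit vectors $\alpha_\tau(A,\sigma)$ at $Ao_2$, which deform $u_{Ao_2}(n_1)$ and are defined where $h_{Ao_2}(n_1)\ge h_{Ao_2}(An_2)$. They do not change when $A$ is followed by a rotation about $Ao_2$.

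\begin{definition}
Let $A\in G$ and $\sigma\in S$.
\begin{enumerate}[label=(\roman*)]
\item We call $\sigma$ an \emph{outer point} of $A$ if $h_2>h_1$ and $\beta_1=u_1$ at $\sigma$.
\item We call $\sigma$ an \emph{inner point} of $A$ if $h_{Ao_2}(n_1)>h_{Ao_2}(An_2)$ and $\alpha_1=u_{Ao_2}(An_2)$ at $\sigma$.
\item We say that $\sigma$ has \emph{positive} (\emph{negative}) \emph{type} if $An_2(\sigma)-n_1(\sigma)$ is future (past) causal.
\item We call $A$ \emph{free} if $An_2\ne n_1$ at every point of $\overline S$.
\end{enumerate}
\end{definition}

By Proposition~\ref{retract}(iii), outer points have positive type and inner points have negative type. By Proposition~\ref{retract}(iv), they are isolated coincidences of index $+1$. In particular they persist, near their original positions, when $A$ is perturbed.

\begin{lemma}\label{free}
Almost every $A\in G$ is free.
\end{lemma}

\begin{proof}
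The group $G$ has dimension six. For $\sigma\in S$, the solutions of $An_2(\sigma)=n_1(\sigma)$ form a coset of a 3-dimensional subgroup, which depends on $\sigma$ in a locally Lipschitz way. The union of these cosets is a null set.

To treat $E$, identify $\Sp^2$ with $\mathbb C\cup\{\infty\}$ so that $\infty\notin\Lambda_1$. By Fubini's theorem, it suffices to fix $A_0\in G$ and consider the maps $z\mapsto A_0z+b$ with $b\in\mathbb C$. Such a map sends $f(\xi)$ to $\xi$ exactly when $b=\xi-A_0f(\xi)$. In case (a), these values of $b$ lie in a locally Lipschitz image of a subset of $\Lambda_1\times\Lambda_2$, and so form a null set.

In case (b), recall that a quasiconformal map is locally of class $W^{1,p}$ for some $p>2$ \cite{AIM}. Continuous planar maps of this class send null sets to null sets \cite{MM}. We apply this, away from the pole, to $\xi\mapsto\xi-A_0F(\xi)$, where $F$ is the quasiconformal extension of $f|_E$.
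\end{proof}

The first counting result compares outer and inner points with ordinary coincidences. Let $B$ be a compact oriented surface, possibly with boundary. Let $b\mapsto(A_b,\sigma_b)\in G\times\overline S$ be continuous, with every $A_b$ free. Given a continuous choice of base points $o_b\in\H^3$, consider the pair of maps
\begin{equation}\label{naive}
b\longmapsto u_{o_b}\big(n_1(\sigma_b)\big),\qquad b\longmapsto u_{o_b}\big(A_bn_2(\sigma_b)\big).
\end{equation}
By freeness, $\sigma_b\in S$ at every coincidence. By Lemma~\ref{causal}, the coincidence set is then the disjoint union of two compact sets $Z^+$ and $Z^-$, of positive and negative type.

\begin{lemma}\label{compare}
Suppose that no point of $\partial B$ has positive type. Then the index of $Z^+$ does not depend on the base points, and it equals the index of $(u_1,\beta_1)$ on $\{h_2>h_1\}$. The corresponding statement holds for negative type, $Z^-$ and $\alpha_1$.
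\end{lemma}

\begin{proof}
Any two choices of base points are homotopic. The coincidences of the homotopy again split into two compact sets according to type, and the positive one avoids $\partial B$. This proves the first assertion.

Now take $o_b=o_1$. Then $Z^+$ is the coincidence set of $(u_1,\beta_0)$ in the open set $\{h_2>h_1\}$. By Proposition~\ref{retract}(iii), the coincidences of the homotopy $(u_1,\beta_\tau)$ in this open set avoid $\partial B$. It remains to see that they form a compact set. At a limit point with $\sigma_b\in S$ and $h_1=h_2$, part (i) gives $u_1=u_2$. At a limit point with $\sigma_b\in E$, we have $\theta=1$, so part (ii) gives $u_1=u_2$. In both cases $A_bn_2=n_1$ at $\sigma_b$, contrary to freeness.

The proof for $Z^-$ is the same, with $o_b=A_bo_2$.
\end{proof}

\begin{proposition}\label{two}
The total number of outer and inner points is two if $A$ is free, and at most two for every $A\in G$. Moreover, if $A$ has two outer points, then $A$ is free.
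\end{proposition}

\begin{proof}
If $A$ is free, apply Lemma~\ref{compare} with $B=\overline S$ and $A_b=A$. Both maps in \eqref{naive} have degree one, so the total index is two. Each outer or inner point contributes $+1$. For general $A$, three such points would persist for nearby free isometries, which exist by Lemma~\ref{free}.

Suppose now that $A$ has two outer points and that $An_2=n_1$ at some $\sigma\in\overline S$. Then $\sigma$ is different from both outer points. We get a contradiction by finding isometries arbitrarily close to $A$ which have an outer or inner point arbitrarily close to $\sigma$.

If $\sigma\in S$, follow $A$ by a small translation along the line through $o_1$ in the direction $u_1(\sigma)$, so that $h_2(\sigma)>h_1(\sigma)$. By continuity, $\beta_1(\sigma)$ is close to $u_1(\sigma)$. A small rotation about $o_1$ then makes $\sigma$ an outer point.

If $\sigma\in E$, choose $\sigma_j\in X_1^*$ converging to $\sigma$ such that $h_2(\sigma_j)/h_1(\sigma_j)$ has a limit $\mu\in[0,\infty]$. The rays of $n_1(\sigma_j)$ and $An_2(\sigma_j)$ converge to the same null ray, so $\mu$ is independent of the base point. After following $A$ by a small translation along a line ending at $\sigma$, we may assume that $\mu\ne1$. If $\mu>1$, then $\beta_1(\sigma_j)$ is defined for large $j$, and it tends to $\sigma$ by Proposition~\ref{retract}(ii). So a small rotation about $o_1$ makes $\sigma_j$ an outer point. If $\mu<1$, a small rotation about $Ao_2$ makes $\sigma_j$ an inner point in the same way.
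\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{manifold}}\label{proof}

\subsection{Widths are preserved}

Let $\ell$ be an oriented line which meets $\inte X_i$, and let $p_\pm$ be its endpoints. There are unique points $\sigma_\pm\in\overline S$ with $u_o(n_i(\sigma_\pm))=p_\pm$ for $o\in\ell$. Each represents either a support plane orthogonal to $\ell$ or an endpoint of $\ell$ in $\Lambda_i$. We call $(\sigma_+,\sigma_-)$ a \emph{diametral pair} of $X_i$. The pair depends continuously on $\ell$ and determines it. By invariance of domain, the diametral pairs of $X_i$ form an open subset of $\overline S\times\overline S$.

For a diametral pair in $S\times S$, the \emph{width} $w=t_o(n_i(\sigma_+))+t_o(n_i(\sigma_-))$ does not depend on $o\in\ell$. The product $\lan n_i(\sigma_+),n_i(\sigma_-)\ran$ equals $-\cosh w$, $-e^w$ or $-2e^w$, according as none, one or both of the vectors are null. In the first case $w>0$.

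\begin{proposition}\label{width}
If $(\sigma_+,\sigma_-)\in S\times S$ is a diametral pair of $X_1$, then
\[
\lan n_2(\sigma_+),n_2(\sigma_-)\ran\ge\lan n_1(\sigma_+),n_1(\sigma_-)\ran .
\]
\end{proposition}

\begin{proof}
Suppose otherwise. Choose the base point $o_1\in\inte X_1$ on the line $\ell$ of the pair, so that $u_1(\sigma_-)=-u_1(\sigma_+)$.

\smallskip
\noindent\emph{Step 1. There is $A\in G$ for which both $\sigma_+$ and $\sigma_-$ are outer points.}
By assumption, the planes or horospheres $n_2(\sigma_\pm)$ have a common perpendicular, along which their width is larger than that of $n_1(\sigma_\pm)$. Here we use that two disjoint support planes of $X_2$, with product less than $-1$, bound a slab containing $X_2$. Hence there is a point $m$ on this perpendicular, with unit tangent vector $p$, such that
\[
n_2(\sigma_\pm)=a_\pm m\pm c_\pm p,\qquad a_\pm>h_1(\sigma_\pm)>0,\quad c_\pm>0 .
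\]
Let $H$ be the plane through $m$ orthogonal to $p$. For $q\in H$ at distance $s$ from $m$, let $\nu_q$ be the unit vector at $q$ pointing to $m$. Then
\begin{equation}\label{slab}
n_2(\sigma_\pm)=a_\pm\cosh s\;q+\big(a_\pm\sinh s\;\nu_q\pm c_\pm p\big).
\end{equation}
So $h_2(\sigma_\pm)>h_1(\sigma_\pm)$ for every $A\in G$ with $Aq=o_1$. By Proposition~\ref{retract}(i), the unit vectors
\[
\beta^\pm_\tau(q)=A^{-1}\beta_\tau(A,\sigma_\pm)\in T_q\H^3
\]
depend only on $q$ and $\tau$.

Trivialize $T\H^3$ over $H$, and consider the pair $(\beta_\tau^+,-\beta_\tau^-)$ on a large disk in $H$ centered at $m$. By \eqref{slab}, the angles between $\beta_0^\pm$ and $\nu_q$ tend to zero as $s\to\infty$. By Proposition~\ref{retract}(ii), the angle between $\beta_\tau^\pm$ and $\beta_0^\pm$ is at most $\arccos\kappa<\pi/2$. So on the boundary of the disk, both $\beta_\tau^+$ and $\beta_\tau^-$ have positive product with $\nu_q$, and the pair has no coincidence there.

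For $\tau=0$ and $q\ne m$, \eqref{slab} shows that the component of $\beta_0^++\beta_0^-$ tangent to $H$ is a positive multiple of $\nu_q$. So $m$ is the only coincidence, and it has index $\pm1$. Therefore $\beta_1^+(q)=-\beta_1^-(q)$ for some $q$. We take $A$ with $Aq=o_1$ and $A\beta_1^+(q)=u_1(\sigma_+)$.

\smallskip
\noindent\emph{Step 2. Rotation about $\ell$.}
Let $R_\omega$ be the rotation about $\ell$ through the angle $\omega\in\R/2\pi\mathbb Z$. The points $\sigma_\pm$ are outer points of every $R_\omega A$. By Proposition~\ref{two}, each $R_\omega A$ is free, has no other outer point, and has no inner point.

Regard $u_1(\sigma_+)$ as the north pole. Let $c(s)\in\overline S$ be the point for which $u_1(c(s))$ has colatitude $s$ on a fixed meridian. For the isometry $A$, define
\[
g(s)=\begin{cases}\beta_1(c(s))&\text{if }c(s)\in S\text{ and }h_2\ge h_1\text{ at }c(s),\\ u_2(c(s))&\text{otherwise.}\end{cases}
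\]
This path is continuous by Proposition~\ref{retract}(i) and (ii). For small $\epsilon>0$, we have $h_2>h_1$ at $c(\epsilon)$ and at $c(\pi-\epsilon)$. By Proposition~\ref{retract}(iv), the colatitude of $g(\epsilon)$ is less than $\epsilon$, and that of $g(\pi-\epsilon)$ is greater than $\pi-\epsilon$.

On the cylinder $B=[\epsilon,\pi-\epsilon]\times\R/2\pi\mathbb Z$, consider the pair
\[
(s,\omega)\longmapsto\big(u_1(c(s)),\,R_\omega g(s)\big).
\]
Its index is $\pm1$. Indeed, keeping the two colatitude inequalities, we can deform $g$ into the path which runs along the meridian from pole to pole at constant speed. For that path there is exactly one coincidence, and it is transverse.

The functions $h_1$ and $h_2$ are the same for all $R_\omega A$. Our pair has no coincidence where $h_2>h_1$, since there are no other outer points. By freeness, it has none where $h_2=h_1$ or $c(s)\in E$. Where $h_2<h_1$, it is the pair \eqref{naive} for the family $(R_\omega A,c(s))$ with base point $o_1$. Hence the set $Z^-$ of this family has index $\pm1$.

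No point of $\partial B$ has negative type, since $h_2>h_1$ there. By Lemma~\ref{compare}, some $R_\omega A$ has an inner point. This is a contradiction.
\end{proof}

Lemma~\ref{free} is symmetric in $X_1$ and $X_2$, so the opposite inequality holds for diametral pairs of $X_2$.

\subsection{Local congruence}

Let $N\subset S$ be non-empty and open. The cone over $n_i(N)$ is an open piece of the graph of the function $\phi$ for $X_i$. Hence
\begin{equation}\label{span}
\text{the span of }n_i(N)\text{ is either }\R^{1,3}\text{ or }x^\perp\text{ for some }x\in X_i .
\end{equation}
In the second case $\phi$ is linear on an open cone, and $x$ is the corresponding face. If $N$ contains a diametral pair of $X_i$, the span contains a timelike vector, so it is $\R^{1,3}$.

\begin{lemma}\label{local}
Let $(\sigma_+,\sigma_-)\in\overline S\times\overline S$ be a diametral pair of both $X_1$ and $X_2$. Then there is an isometry $A$ of $\H^3$ such that $n_1=An_2$ near $\sigma_+$ and $\sigma_-$.
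\end{lemma}

\begin{proof}
Choose open neighborhoods of $\sigma_\pm$ whose product consists of diametral pairs of both sets. Let $N_\pm$ be their intersections with $S$. Since $S$ is dense, it suffices to find $A$ on $N_+\cup N_-$.

Give $\R^{1,3}\oplus\R^{1,3}$ the nondegenerate quadratic form $Q(v_1,v_2)=\lan v_1,v_1\ran-\lan v_2,v_2\ran$. For open $N\subset S$, let $V(N)$ be the span of the vectors $(n_1(\sigma),n_2(\sigma))$ with $\sigma\in N$. By Proposition~\ref{width} and its opposite, $V(N_+)$ and $V(N_-)$ are $Q$-orthogonal.

\smallskip
\noindent\emph{Case 1. Some non-empty open subset $N$ of $N_+$ or $N_-$ has $\dim V(N)=3$.}
Say $N\subset N_+$. By \eqref{span}, $n_i(N)$ spans $x_i^\perp$ with $x_i\in X_i$, and $n_1=Ln_2$ on $N$ for a linear map $L:x_2^\perp\to x_1^\perp$. This map sends an open subset of the unit sphere into the unit sphere, so it is orthogonal. Extend it by $Lx_2=x_1$. Replacing $X_2$ by $LX_2$, we may assume that $n_1=n_2$ on $N$ and that $x_1=x_2=x$.

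For $\sigma\in N_-$, orthogonality shows that $n_1(\sigma)$ and $n_2(\sigma)$ have the same component in $x^\perp$. They also have the same norm, and $\lan n_i(\sigma),x\ran\le0$. So they are equal. We now repeat this argument with $N_-$ in place of $N$, using \eqref{span}, and obtain $n_1=n_2$ on $N_+$.

\smallskip
\noindent\emph{Case 2. There is no such subset.}
Then both spaces $V(N_\pm)$ have dimension at least four. So both have dimension four, and each is the orthogonal complement of the other.

The map $(n_1,n_2)$ is locally Lipschitz in the chart $u_1$. Choose a point of $N_+$ at which it is differentiable. There $\lan dn_1,dn_1\ran=\lan dn_2,dn_2\ran$, by Proposition~\ref{cat}(ii) or by the choice of null lifts. Hence $(n_1,n_2)$ and its two partial derivatives span a hyperplane of $V(N_+)$ on which $Q$ vanishes. So the restriction of $Q$ to $V(N_+)$ is a product of two linear forms.

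Since $Q(n_1,n_2)=0$ on $N_+$, one of these linear forms vanishes on a non-empty open subset of $N_+$. As we are not in Case 1, that form is zero. Thus $Q$ vanishes on $V(N_+)$, and $V(N_+)=V(N_-)$. By \eqref{span}, this space projects onto both factors. So it is the graph of a Lorentz transformation $A$, with $n_1=An_2$ on $N_+\cup N_-$.

Finally, the cone spanned by the vectors of a diametral pair contains timelike vectors. All of them are future directed, because $h_o>0$ on this cone for $o\in\inte X_i$. Hence $A$ preserves $\H^3$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Choose $o_i\in\inte X_i$. Let $j_i$ be the involution of $\overline S$ which corresponds to the antipodal map under $u_{o_i}\circ n_i$. The composition $j_1\circ j_2$ has degree one, so it has a fixed point $\sigma$. Then $(\sigma,j_1\sigma)$ is a diametral pair of both sets. By Lemma~\ref{local}, after moving $X_2$ we may assume that $n_1=n_2$ near both points of this pair. We must show that $n_1=n_2$ everywhere.

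Consider the connected space
\[
\mathcal P=\{(z_1,z_2)\in\inte X_1\times\inte X_2:z_1\ne z_2\}.
\]
The line through $z_1$ and $z_2$ determines a diametral pair $(\sigma_+,\sigma_-)$ of $X_1$. Call $(z_1,z_2)$ \emph{good} if $n_1=n_2$ near $\sigma_+$ and $\sigma_-$. The good set is open, and it is non-empty by the previous paragraph.

It is also closed. At a limit of good points we have $n_1=n_2$ at $\sigma_\pm$, and the line meets $\inte X_2$. So the pair is diametral for $X_2$ as well. Lemma~\ref{local} gives an isometry $A$ with $n_1=An_2$ near $\sigma_\pm$. This isometry fixes $n_2$ on neighborhoods of a nearby good pair, so it is the identity by \eqref{span}. Therefore every point of $\mathcal P$ is good.

We claim that $\inte X_1\subset X_2$. Suppose that $z_1\in\inte X_1-X_2$, and let $x$ be the point of $X_2$ nearest to $z_1$. The plane through $x$ orthogonal to $[z_1,x]$ supports $X_2$ and strictly separates it from $z_1$. Take $z_2\in\inte X_2$ close to $x$. By continuity, one of the support planes of $X_2$ orthogonal to the line $z_1z_2$ still has $z_1$ on its outer side. But $(z_1,z_2)$ is good, so this plane supports $X_1$ with the same outward normal. This contradiction proves the claim.

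In particular, $X_1$ and $X_2$ have a common interior point $o$. Every point of $\overline S$ belongs to the diametral pair of some line through $o$, and every such line comes from a point of $\mathcal P$. Hence $n_1=n_2$ on $\overline S$. This proves Theorem~\ref{main}, and with it Theorem~\ref{compact}. \qed

\subsection{Proof of Theorem~\ref{manifold}}

If $\Gamma_1$ is trivial, this is Theorem~\ref{compact}. Otherwise $\Gamma_i$ is an infinite convex cocompact group, and the ideal boundary $\Lambda_i$ of $X_i$ is its limit set. By a theorem of Ahlfors~\cite{Ahl}, $\Lambda_i$ has zero area. The isomorphism $\varphi_*$ is induced by a homeomorphism of the manifolds with boundary. So by Marden's isomorphism theorem~\cite{Mar}, it is induced by a quasiconformal homeomorphism $F$ of $\Sp^2$, of either orientation.

We first check that $X_i$ is thick at infinity. If $\partial X_i$ met the convex hull of $\Lambda_i$, then a support plane at a common point would meet that hull in a set containing a complete geodesic. This geodesic would lie in $\partial X_i$, contrary to the hypothesis. By cocompactness, $X_i$ therefore contains a uniform neighborhood of the hull. A plane whose closure contains a point of $\Lambda_i$ contains a ray asymptotic to a geodesic of the hull, and so it meets $\inte X_i$.

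Let $f:X_1^*\to X_2^*$ be the equivariant isometry. We show that it extends continuously by $F|_{\Lambda_1}$. Let $\sigma_k\in X_1^*$ converge to $\xi\in\Lambda_1$. Write $\sigma_k=\gamma_k\tau_k$, with $\gamma_k\in\Gamma_1$ and with $\tau_k$ in a fixed compact subset of $X_1^*$. Pass to a subsequence with $\gamma_ko\to\xi'$ and $\gamma_k^{-1}o\to\eta$ in $\Lambda_1$. Then the normalized matrices $\gamma_k/\|\gamma_k\|$ converge to $v\mapsto-\lan v,\eta\ran\xi'$, for suitable future null representatives of $\eta$ and $\xi'$. By thickness, $-\lan\tau_k,\eta\ran$ is bounded below by a positive number. So $\sigma_k\to\xi'$, and $\xi'=\xi$. The same argument in $X_2$ shows that
\[
f(\sigma_k)=\varphi_*(\gamma_k)f(\tau_k)\longrightarrow\lim_k\varphi_*(\gamma_k)o=F(\xi).
\]

Thus condition (b) of Theorem~\ref{main} holds, and $f$ is induced by an isometry $A$ of $\H^3$. Then $AX_1=X_2$. Since $X_1^*$ spans $\R^{1,3}$, equivariance gives $A\gamma A^{-1}=\varphi_*(\gamma)$ for all $\gamma\in\Gamma_1$. So $A$ descends to an isometry $M_1\to M_2$, which is homotopic to $\varphi$ because $M_2$ is aspherical. \qed

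\begin{thebibliography}{BDMS21}

\bibitem[Ahl66]{Ahl} L.~V. Ahlfors. Fundamental polyhedrons and limit point sets of Kleinian groups. \emph{Proc. Nat. Acad. Sci. U.S.A.} 55 (1966).

\bibitem[AIM09]{AIM} K.~Astala, T.~Iwaniec and G.~Martin. \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}. Princeton University Press, 2009.

\bibitem[BI08]{BI} A.~I. Bobenko and I.~Izmestiev. Alexandrov's theorem, weighted Delaunay triangulations, and mixed volumes. \emph{Ann. Inst. Fourier} 58 (2008).

\bibitem[BDMS21]{BDMS} F.~Bonsante, J.~Danciger, S.~Maloni and J.-M. Schlenker. The induced metric on the boundary of the convex hull of a quasicircle in hyperbolic and anti-de Sitter geometry. \emph{Geom. Topol.} 25 (2021).

\bibitem[BH99]{BH} M.~R. Bridson and A.~Haefliger. \emph{Metric Spaces of Non-Positive Curvature}. Springer, 1999.

\bibitem[CD95]{CD} R.~Charney and M.~Davis. The polar dual of a convex polyhedral set in hyperbolic space. \emph{Michigan Math. J.} 42 (1995).

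\bibitem[CS22]{CS} Q.~Chen and J.-M. Schlenker. The geometric data on the boundary of convex subsets of hyperbolic manifolds. arXiv:2210.11782.

\bibitem[DS24]{DS1} B.~Dular and J.-M. Schlenker. Convex co-compact hyperbolic manifolds are determined by their pleating lamination. arXiv:2403.10090.

\bibitem[DS26]{DS2} B.~Dular and J.-M. Schlenker. Convex co-compact hyperbolic manifolds are determined by the induced metric on the boundary of their convex core. arXiv:2612.00396.

\bibitem[FS19]{FS} F.~Fillastre and D.~Slutskiy. Embeddings of non-positively curved compact surfaces in flat Lorentzian manifolds. \emph{Math. Z.} 291 (2019).

\bibitem[HS93]{HS} Z.-X. He and O.~Schramm. Fixed points, Koebe uniformization and circle packings. \emph{Ann. of Math.} 137 (1993).

\bibitem[Lab91]{Lab} F.~Labourie. Probl\`eme de Minkowski et surfaces \`a courbure constante dans les vari\'et\'es hyperboliques. \emph{Bull. Soc. Math. France} 119 (1991).

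\bibitem[LLR26]{LLR} F.~Luo, Y.~Luo and Z.~Rao. A rigidity theorem for convex sets in hyperbolic 3-space. arXiv:2602.23558.

\bibitem[LP21]{LP} A.~Lytchak and A.~Petrunin. Short retractions of CAT(1) spaces. \emph{Proc. Amer. Math. Soc.} 149 (2021).

\bibitem[MM73]{MM} M.~Marcus and V.~J. Mizel. Transformations by functions in Sobolev spaces and lower semicontinuity for parametric variational problems. \emph{Bull. Amer. Math. Soc.} 79 (1973).

\bibitem[Mar74]{Mar} A.~Marden. The geometry of finitely generated Kleinian groups. \emph{Ann. of Math.} 99 (1974).

\bibitem[Pog73]{Pog} A.~V. Pogorelov. \emph{Extrinsic Geometry of Convex Surfaces}. American Mathematical Society, 1973.

\bibitem[Pro22]{Pro} R.~Prosanov. Dual metrics on the boundary of strictly polyhedral hyperbolic 3-manifolds. arXiv:2203.16971.

\bibitem[RH93]{RH} I.~Rivin and C.~D. Hodgson. A characterization of compact convex polyhedra in hyperbolic 3-space. \emph{Invent. Math.} 111 (1993).

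\bibitem[Sch96]{S96} J.-M. Schlenker. Surfaces convexes dans des espaces lorentziens \`a courbure constante. \emph{Comm. Anal. Geom.} 4 (1996).

\bibitem[Sch06]{S06} J.-M. Schlenker. Hyperbolic manifolds with convex boundary. \emph{Invent. Math.} 163 (2006).

\bibitem[Sch21]{S21} J.-M. Schlenker. The Weyl problem for unbounded convex domains in $\H^3$. arXiv:2106.02101.

\bibitem[Schr91]{Sch} O.~Schramm. Rigidity of infinite (circle) packings. \emph{J. Amer. Math. Soc.} 4 (1991).

\bibitem[Zha26]{Zhao} X.~Zhao. Rigidity theorems for the Weyl problem of convex surfaces in hyperbolic 3-space. arXiv:2606.15402.

\end{thebibliography}

\end{document}
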